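\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\renewcommand{\AA}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\kE}{\mathcal{E}}
\newcommand{\kH}{\mathcal{H}}
\newcommand{\kL}{\mathcal{L}}
\newcommand{\kO}{\mathcal{O}}
\newcommand{\kP}{\mathcal{P}}
\newcommand{\kS}{\mathcal{S}}
\newcommand{\kV}{\mathcal{V}}
\newcommand{\kZ}{\mathcal{Z}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fX}{\mathfrak{X}}
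\newcommand{\bK}{\mathbf{K}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\hT}{\widehat{\mathsf{T}}}
\newcommand{\upi}{\underline{\pi}}
\newcommand{\lar}{\longrightarrow}
\DeclareMathOperator{\GL}{\mathsf{GL}}
\DeclareMathOperator{\SL}{\mathsf{SL}}
\DeclareMathOperator{\Ext}{\mathsf{Ext}}
\DeclareMathOperator{\gr}{\mathsf{gr}}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Hall algebras and the Paley--Wiener theorem]{Hall algebras of weighted projective curves and a Paley--Wiener theorem for automorphic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The vector bundle part of the Hall algebra of a weighted projective curve is a space of compactly supported automorphic functions. We describe such spaces in spectral terms, for every connected reductive group over every global field and at every level. The functions whose constant terms vanish beyond a given point correspond to a Hardy space of families satisfying the functional equations of Eisenstein series. Over number fields we deduce a Paley--Wiener theorem for the Schwartz space of an automorphic quotient of arbitrary rank. For the complete Hall algebra of a weighted projective curve of any type, we obtain a decomposition of PBW type whose terms are spaces of sections of vector bundles on toric varieties.
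\end{abstract}

\maketitle

\section{Introduction}

Kapranov \cite{Ka} discovered that the Hall algebra of a curve over a finite field is an algebra of automorphic functions, which are multiplied by forming Eisenstein series. Here we describe the underlying space of this algebra for every weighted projective curve. We do so by solving the same problem for all reductive groups over global fields.

Burban and Schiffmann \cite{BS} studied the composition subalgebra of the Hall algebra of a weighted projective line. In domestic and tubular type they found bases of PBW type, using that every coherent sheaf is a direct sum of semistable ones. This property fails in wild type. Moreover, the composition algebra misses all cusp forms of higher rank. An approach which does not depend on the type is given by constant terms. They embed the Hall algebra into a shuffle algebra: see \cite{ScV, KSV1} for curves, \cite{Lin} for composition algebras of weighted curves, and \cite{KSV2} for $\mathrm{Spec}\,\ZZ$. The difficulty is to decide which functions lie in the image. For the spherical Hall algebra of a generic curve, this was done in \cite{NSS}.

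This is a case of the Paley--Wiener problem for automorphic forms. Langlands \cite{La} characterized the Eisenstein transforms of square integrable functions on $G(F)\backslash G(\AA)$, and one asks for the transforms of the functions which decay in the cusps. Casselman gave the answer for congruence subgroups of $\SL_2(\ZZ)$ in \cite{Ca1} and discussed the problem of higher rank in \cite{Ca2}. In higher rank the transforms have poles along many hyperplanes, whose positions and orders are unknown for a general group. To our knowledge, no Paley--Wiener theorem has been proved in this generality, over number fields or over function fields.

Our results are as follows. Let $G$ be a connected reductive group over a global field $F$. Fix a level and a cuspidal datum, and let $\kH$ be the corresponding summand of the automorphic $L^2$-space. An element $f\in\kH$ is the same as a family of square integrable functions $\widehat f_P(\pi,\lambda)$ satisfying the functional equations. Here $P$ is a standard parabolic subgroup, $\pi$ is a discrete automorphic representation of its Levi factor, and $\lambda$ is a unitary unramified character. We call the length of the real parts of the cuspidal exponents of $\pi$ its \emph{height}. Only finitely many heights $t$ occur, and $f=\sum_t f_t$.

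For a point $T$ of the positive chamber we compare two subspaces of $\kH$. The first one, $\kV^T$, consists of the functions whose constant terms vanish beyond $T$. The second one, $\kP^T$, consists of the families which extend holomorphically in $\lambda$ to the tube over the negative chamber, with exponential type $T$. We prove that for sufficiently regular $T$ the orthogonal projection $\kV^T\to\kP^T$ is an isomorphism, and that there are exact sequences
$$
0\lar \kV^T_{<t}\lar \kV^T_{\le t}\xrightarrow{\,f\mapsto f_t\,}\kP^T_t\lar 0
$$
(Theorem \ref{T:main}). Thus the component of largest height has no poles in the chamber, and it is subject to no further condition. Over a function field, the union of the spaces $\kV^T$ is the space of compactly supported functions in $\kH$. Over a number field, we deduce the same exact sequences for the Schwartz space (Theorem \ref{T:Schwartz}).

Next, we return to the Hall algebra of a weighted projective curve. The span of the bundles with bounded Harder--Narasimhan polygon has a canonical filtration. Its quotients are spaces of invariant sections of vector bundles on permutohedral varieties, glued from intertwining operators (Theorem \ref{T:Hall}). This holds for all weights and in every genus. For the composition algebra of a weighted projective line, the quotients are indexed by partitions of the rank (Corollary \ref{C:composition}).

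The proof uses no information about poles of Eisenstein series away from the unitary axis. A constant term is the sum of a square integrable principal part and a remainder, and the remainder satisfies a linear recursion under each Hecke operator at one auxiliary place. For a central translation, the recursion shows that $\kP^T$ is almost contained in $\kV^T$. For Hecke operators of degree zero, it shows that no non-zero element of $\kV^T$ is orthogonal to $\kP^T$.

Several ingredients have a history. Langlands constructed the residual spectrum by an induction on the length of the exponents. Over number fields, Franke \cite{Fr} filtered the space of automorphic forms in a similar way; for function fields see also \cite[Appendix II]{MW}. These results concern finitely many spectral parameters at a time. Our filtration should be regarded as a global dual version of Franke's, whose theorem we do not use. Principal parts of constant terms and their separation from the remainder are basic in \cite{SV} and \cite{De}, and Proposition \ref{P:estimate} is a relative of Arthur's asymptotic formula \cite{Ar2}. For shuffle algebras, filtrations indexed by partitions are used by Negu\c{t} \cite{Ne}, following Feigin and Odesskii. An analogy between truncation and toric varieties was developed by Asgari and Kaveh \cite{AK}.

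\vspace{1mm}
\noindent
\emph{Notation}. All vector spaces are complex. We write $\AA$ for the ad\`eles of $F$. The letter $C$ denotes positive constants which may change from line to line. They never depend on the point $T$ or on the function being estimated.

\section{Generalities on automorphic forms}\label{S:general}

We fix a minimal parabolic subgroup $P_0\subset G$, a Levi factor $M_0$, and a maximal compact subgroup $\bK\subset G(\AA)$ in good position. All parabolic subgroups $P=M_PN_P$ are standard, and the letter $Q$ is reserved for the maximal proper ones. Let $Z_P$ be the maximal split torus in the centre of $M_P$, and let $\delta_P$ be the modulus character. Choose a closed subgroup $A\subset Z_G(\AA)$ which maps injectively to $G(\AA)/G(\AA)^1$ with cocompact image. Over a number field we take the usual connected split component. Put
$$
[G]_P=A\,N_P(\AA)M_P(F)\backslash G(\AA),\qquad [G]=[G]_G,\qquad \kL_P=M_P(\AA)/A\,M_P(\AA)^1 .
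$$
The constant term of a function $f$ along $P$ is denoted by $f_P$. The Iwasawa decomposition gives a map $H_P:[G]_P\to\kL_P$.

The group $\kL_P$ is a real vector space $\fa_P$ if $F$ is a number field. Otherwise it is finitely generated, and we put $\fa_P=\kL_P\otimes\RR$. Let $X_P$ be the group of characters of $\kL_P$, written as $H\mapsto e^{\langle\lambda,H\rangle}$, and let $X_P^u$ be the subgroup of unitary ones. Each $Q$ determines a simple root $\alpha_Q$ and a fundamental weight $\varpi_Q$. Let $C_P\subset\fa_P^*$ be the open cone spanned by the $\varpi_Q$ with $Q\supset P$. For $T\in\fa_{P_0}$ put $d(T)=\min_Q\alpha_Q(T)$, and let $\chi_Q^T$ be the characteristic function of
$$
\bigl\{x\in[G]_Q\;\big|\;\varpi_Q(H_Q(x))>\varpi_Q(T)\bigr\}.
$$
We shall need the following known results.

\medskip
\noindent
$1$. The space $L^2([G])$ is the orthogonal sum of subspaces $L^2_\fX$ indexed by cuspidal data \cite[II.2.4]{MW}. A cuspidal datum is a pair $(M_P,\sigma)$, with $\sigma$ a unitary cuspidal representation, taken up to conjugation and twisting by $X_P^u$. We fix $\fX$, represented by $\sigma$, and an open subgroup $K$ of the non-archimedean part of $\bK$. We put $\kH=(L^2_\fX)^K$. All functions below are right $K$-invariant, and all constants may depend on $\fX$ and $K$.

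\medskip
\noindent
$2$. Let $\pi$ be an irreducible unitary representation of $M_P(\AA)/A$ which occurs in the discrete spectrum modulo the centre. Let $I(P,\pi)$ be the Hilbert space of automorphic functions on $[G]_P$ which are induced from the $\pi$-isotypic part of the discrete spectrum and belong to $\fX$. Let $\Pi_P$ be the set of those $\pi$ for which $I(P,\pi)\neq0$. The group $X_P^u$ acts on $\Pi_P$, and $\varphi\mapsto\varphi_\lambda=e^{\langle\lambda,H_P\rangle}\varphi$ identifies $I(P,\pi)$ with $I(P,\pi\otimes\lambda)$.

For $\bK$-finite $\varphi\in I(P,\pi)$, the Eisenstein series $E(\varphi_\lambda)$ and the intertwining operators $M(w)\varphi_\lambda$ are meromorphic in $\lambda\in X_P$. They are regular on $X_P^u$, where the operators $M(w)$ are unitary. Consider the Hilbert space of square integrable families $s_P(\pi)\in I(P,\pi)$ satisfying the \emph{functional equations}
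$$
s_{P'}(w\pi)=M(w)\,s_P(\pi)
$$
for all Weyl elements $w$ carrying $M_P$ to $M_{P'}$. For suitable invariant measures on the sets $\Pi_P$, the map
\begin{equation}\label{E:packet}
s\longmapsto\sum_P\int_{\Pi_P}E\bigl(s_P(\pi)\bigr)\,d\pi
\end{equation}
extends to a unitary isomorphism of this space with $\kH$, see \cite{La} and \cite[VI.2]{MW}. We denote its inverse by $f\mapsto\widehat f$. The same theorem holds for $L^2([G]_Q)$, with the parabolic subgroups $P\subset Q$ and the Eisenstein series $E^Q$ of the group $M_Q$.

Define $\widehat f_P(\pi,\lambda)\in I(P,\pi)$ by $\widehat f_P(\pi\otimes\lambda)=\widehat f_P(\pi,\lambda)_\lambda$, and let
$$
\check f_P(\pi,H)=\int_{X_P^u}\widehat f_P(\pi,\lambda)\,e^{\langle\lambda,H\rangle}\,d\lambda\qquad(H\in\kL_P)
$$
be its Fourier transform.

\medskip
\noindent
$3$. For $\bK$-finite $\varphi\in I(P,\pi)$ there is an identity of meromorphic functions
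\begin{equation}\label{E:constant}
E(\varphi_\lambda)_Q=\sum_w E^Q\bigl(M(w)(\varphi_\lambda)_{P_w}\bigr),
\end{equation}
see \cite[\S6]{BL}. Here $w$ runs over the shortest representatives of the double cosets of the relative Weyl group modulo those of $M_Q$ and $M_P$. The subgroup $P_w\subset P$ has Levi factor $M_P\cap w^{-1}M_Qw$. We call a term \emph{principal} if $P_w=P$.

For $a\in Z_Q(\AA)$ put $(\theta_au)(x)=\delta_Q(a)^{-1/2}u(ax)$. Let $\lambda$ be unitary and generic. Then $\theta_a$ acts on each principal term by a scalar of absolute value one. If $\alpha_Q(H_Q(a))>0$, then every other term is a sum of generalized eigenvectors of $\theta_a$ with eigenvalues of absolute value less than one. Indeed, $\varphi$ is square integrable modulo the centre. So the real parts of its exponents along $P_w$ are combinations, with negative coefficients, of the simple roots of $M_P$ which are not roots of $M_{P_w}$ \cite[I.4.11]{MW}. The element $w$ maps these to roots of $N_Q$.

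\medskip
\noindent
$4$. Let $\tau_P$ and $\widehat\tau_P$ be the characteristic functions of the open cones in $\fa_P$ defined by the simple roots and by the fundamental weights. Arthur's truncation operator is
$$
(\Lambda^Tf)(x)=\sum_P(-1)^{\dim\fa_P}\sum_{\gamma\in P(F)\backslash G(F)}\widehat\tau_P\bigl(H_P(\gamma x)-T\bigr)f_P(\gamma x).
$$
The operator $\Lambda^{T,P}$ on $[G]_P$ is defined in the same way for $M_P$. It commutes with multiplication by functions of $H_P$, and it does not change when a vector of $\fa_P$ is added to $T$. There is a constant $c_0$ such that for $d(T)\ge c_0$ all these operators are orthogonal projections on the respective $L^2$-spaces, and
$$
\Lambda^Tf=f\iff\chi_Q^Tf_Q=0\ \text{ for all }Q .
$$
Moreover, there is the inversion formula
\begin{equation}\label{E:inversion}
f(x)=\sum_P\sum_{\gamma\in P(F)\backslash G(F)}(B_P^Tf)(\gamma x),\qquad B_P^Tf:=\tau_P(H_P-T)\,\Lambda^{T,P}f_P .
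\end{equation}
See \cite[\S1]{Ar1}, and \cite{LL} for function fields. The vanishing of $\chi_Q^Tf_Q$ can be tested on the cuspidal components of $f$ \cite[I.3.7]{MW}. Hence $\Lambda^T$ preserves $\kH$.

\medskip
The formula for $B_P^T$ also makes sense for locally square integrable functions on $[G]_Q$, if $Q\supset P$.

\begin{lemma}\label{L:norm}
Let $d(T)\ge c_0$.
\begin{enumerate}
\item For $f\in L^2([G])$ we have $\|(1-\Lambda^T)f\|^2=\sum_{P\neq G}\|B_P^Tf\|^2$.
\item For $P\subset Q$ and $u\in L^2([G]_Q)$ we have $\|B_P^Tu\|\le\|\chi_Q^Tu\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
First let $f$ be continuous with compact support. By reduction theory, the function $g_P=\tau_P(H_P-T)f_P$ has compact support in $[G]_P$. Pair (\ref{E:inversion}) with $f$ and unfold the sums, which are finite on compact sets. This gives
$$
\|f\|^2=\sum_P\bigl\langle\Lambda^{T,P}g_P,g_P\bigr\rangle=\sum_P\|B_P^Tf\|^2 .
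$$
Each $B_P^T$ is continuous from $L^2$ to $L^2_{\mathrm{loc}}$, so the identity extends to all $f\in L^2([G])$. Since $B_G^T=\Lambda^T$, the first claim follows.

Apply the same identity for the group $M_Q$ to the function $\chi_Q^Tu$. It shows that $\tau_P^Q(H_P-T)\chi_Q^T\Lambda^{T,P}u_P$ has norm at most $\|\chi_Q^Tu\|$, where $\tau_P^Q$ is defined by the simple roots of $M_Q$. As $\tau_P(H_P-T)\le\tau_P^Q(H_P-T)\chi_Q^T$, the second claim follows.
\end{proof}

\section{Hecke operators and constant terms}

\subsection{Satake parameters and heights}
Choose a finite place $v$ at which $G$ splits and at which $K$ contains the hyperspecial subgroup $\bK_v$. We may assume that $\bK_v$ is in good position with respect to a split maximal torus $\mathsf T\subset M_0$ over $F_v$. Let $q_v$ be the order of the residue field and $\hT$ the dual torus. Let $W$ and $W_P$ be the Weyl groups of $\mathsf T$ in $G$ and in $M_P$.

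By the Satake isomorphism, the spherical Hecke algebra of $M_P(F_v)$ is $\kZ_P=\CC[\hT]^{W_P}$. It acts on functions on $[G]_P$ through the Iwasawa decomposition at $v$, normalized by $\delta_P^{1/2}$. On $L^2([G]_P)$ it acts by bounded operators, and the adjoint of $\sum a_\mu e^\mu$ is $\sum\overline a_\mu e^{-\mu}$. Here $\mu$ runs over cocharacters of $\mathsf T$, and $e^\mu$ is the corresponding function on $\hT$. The subalgebra $\kZ_G\subset\kZ_P$ acts by the usual Hecke operators of $G(F_v)$.

Every $\pi\in\Pi_P$ has a Satake parameter $c(\pi)\in\hT/W_P$. If $P\subset Q$, then $h\in\kZ_Q$ acts on the $\pi$-component of $L^2([G]_Q)$ by the scalar $h(c(\pi))$.

For $c\in\hT$ define $\eta(c)\in X^*(\mathsf T)\otimes\RR$ by $|e^\mu(c)|=q_v^{-\langle\eta(c),\mu\rangle}$, and put $\eta(\pi)=\eta(c(\pi))$. Since $\pi$ has a unitary central character, $\eta(\pi)$ lies in the span of the roots of $M_P$. We fix a Euclidean norm on the absolute root datum of $G$ which is invariant under the Weyl group and the Galois group. It gives norms on $X^*(\mathsf T)\otimes\RR$, on its dual space, and on all $\fa_P^*$.

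\begin{definition}
Let $\pi\in\Pi_P$, and let $\nu$ be the real part of a cuspidal exponent of an automorphic form in $I(P,\pi)$. The \emph{height} of $\pi$ is $t(\pi)=\|\nu\|$.
\end{definition}

\begin{lemma}\label{L:height}
We have $\|\eta(\pi)\|^2=\|\eta(\sigma)\|^2+t(\pi)^2$. In particular, the height does not depend on the chosen exponent, and it is invariant under twisting and conjugation. Each set $\Pi_P$ consists of finitely many orbits of $X_P^u$.
\end{lemma}

\begin{proof}
The exponent belongs to a representation $\sigma'\otimes\nu$ of a Levi subgroup $L$, where $\sigma'$ is a unitary twist of a conjugate of $\sigma$. Comparing Hecke eigenvalues, we see that $\eta(\pi)$ is conjugate to $\eta(\sigma')+\nu$. The first summand lies in the span of the roots of $L$, and the second is orthogonal to this span. This proves the formula.

Over a function field the finiteness is a part of the spectral theorem. Over a number field this is so for the representations which contain one of finitely many types of the archimedean maximal compact subgroup. We reduce to that case. Normalize $\sigma$ and $\pi$ to be trivial on the connected split components of the centres. Then the cuspidal exponents of $\pi$ are real \cite[Chapter 7]{La}. They are bounded by the formula just proved, because Satake parameters of unitary representations are bounded. Hence the infinitesimal characters of the $\pi_\infty$ are bounded, and their lowest types lie in a finite set \cite[Chapter 5]{Vo}.
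\end{proof}

We obtain a finite orthogonal decomposition $\kH=\bigoplus_t\kH_t$, and we write $f=\sum_tf_t$. The subspaces $\kH_{\le t}$ and $\kH_{<t}$ have the obvious meaning. They are stable under all Hecke operators of level $K$ and do not depend on $v$.

\subsection{The principal part of a constant term}
Let $\kH^\circ\subset\kH$ be the dense subspace of $\bK$-finite functions $f$ such that $\widehat f$ is bounded with compact support. For such $f$ the integral (\ref{E:packet}) converges locally uniformly, and we may insert (\ref{E:constant}) into it. Let $j_Qf$ be the contribution of the principal terms. By the functional equations, $j_Qf$ is a sum over $P\subset Q$ of the integrals of $E^Q(\widehat f_P(\pi))$, with positive weights which are constant on each orbit in $\Pi_P$.

By the spectral theorem for $M_Q$, the map $j_Q$ extends to a bounded operator
$$
j_Q:\kH\lar L^2([G]_Q).
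$$
Up to positive weights, the spectral family of $j_Qf$ is the subfamily $(\widehat f_P)_{P\subset Q}$. We define the \emph{remainder}
$$
R_Q:\kH\lar L^2_{\mathrm{loc}}([G]_Q),\qquad R_Qf=f_Q-j_Qf .
$$
This map is continuous.

\begin{lemma}\label{L:support}
Let $\beta\ge0$ be a measurable function on $\kL_Q$. Up to positive constant factors in the individual summands, $\|\beta(H_Q)\,j_Qf\|^2$ is equal to
$$
\sum_{P\subset Q}\ \sum_{\pi\in\Pi_P/X_P^u}\ \int_{\kL_P}\beta(H)^2\,\|\check f_P(\pi,H)\|^2\,dH .
$$
If $\beta$ is bounded, then multiplication by $\beta(H_Q)$ commutes with the decomposition by heights.
\end{lemma}

\begin{proof}
For $\mu\in X_Q^u$ we have $e^{\langle\mu,H_Q\rangle}E^Q(\varphi)=E^Q(\varphi_\mu)$. Hence multiplication by $e^{\langle\mu,H_Q\rangle}$ translates the spectral family by $\mu$, and so multiplies its Fourier transform by $e^{\langle\mu,H\rangle}$. It follows that multiplication by any function of $H_Q$ corresponds to multiplication of the Fourier transform by the same function. It remains to apply the Plancherel formula.
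\end{proof}

\subsection{A recursion for the remainder}
For each $Q$ choose an element $a_Q\in Z_Q(F_v)$ which is the value of a cocharacter of $Z_Q$ at a uniformizer and satisfies $\alpha_Q(H_Q(a_Q))>0$. Then $\theta=\theta_{a_Q}$ is an element of $\kZ_Q$, namely the monomial attached to a cocharacter of $Z_Q$.

For a height $t$, let $\Sigma_Q(t)$ be the set of points $c\in\hT$ such that $|\theta(c)|<1$ and $c$ is $W$-conjugate to the Satake parameter of some $\pi\in\bigcup_P\Pi_P$ of height at most $t$. By Lemma \ref{L:height}, the function $\eta$ takes only finitely many values on $\Sigma_Q(t)$. In particular, every $h\in\kZ_Q$ is bounded on this set. Put $m=|W|/|W_Q|$.

\begin{proposition}\label{P:recursion}
If $\Sigma_Q(t)$ is empty, then $R_Q$ vanishes on $\kH_{\le t}$. Otherwise, let $h\in\kZ_Q$ and $b>b_0\ge\sup_{\Sigma_Q(t)}|h|$. Then there are operators $S_{N,i}$ on $\kH_{\le t}$, for $N\ge0$ and $0\le i<m$, such that $\|S_{N,i}\|\le Cb^N$ with $C$ independent of $N$, and
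$$
h^NR_Qf=\sum_{i=0}^{m-1}h^iR_Q\bigl(S_{N,i}f\bigr)\qquad(f\in\kH_{\le t}).
$$
\end{proposition}

\begin{proof}
Let $\pi\in\Pi_P$ have height at most $t$ and be generic in its orbit, and put $c=c(\pi)$. For $\bK$-finite $\varphi\in I(P,\pi)$, let $R(\varphi)$ be the sum of the non-principal terms of $E(\varphi)_Q$. It is an eigenfunction of $\kZ_G$ with eigenvalue $c$, since $E(\varphi)_Q$ and the principal terms are. As $\kZ_Q$ is finite over $\kZ_G$, the module $\kZ_Q\cdot R(\varphi)$ is finite-dimensional. By item $3$ of Section \ref{S:general}, its support lies in $\Sigma_Q(t)$. If this set is empty, then $R(\varphi)=0$, and the first claim follows.

In general, all eigenvalues of $h$ on this module have absolute value at most $b_0$. The polynomial $\prod_{w\in W_Q\backslash W}(Y-h(w\,\cdot))$ has coefficients in $\kZ_G$ and has $h$ as a root. Hence the module is annihilated by $\prod_w(h-h(wc))$, and the factors with $|h(wc)|>b_0$ act invertibly on it. Let $B_c(Y)$ be obtained from $\prod_w(Y-h(wc))$ by replacing each of these factors by $Y$. Then $B_c$ is monic of degree $m$, its roots have absolute value at most $b_0$, and $B_c(h)R(\varphi)=0$.

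Write $Y^N\equiv\sum_{i<m}s_{N,i}(c)Y^i$ modulo $B_c$. By Lemma \ref{L:division}, we have $|s_{N,i}(c)|\le Cb^N$ uniformly in $c$. The functions $s_{N,i}$ are measurable and $W$-invariant. So multiplication by $s_{N,i}(c(\pi))$ preserves the functional equations and defines an operator $S_{N,i}$ of the required norm. The formula holds for $f\in\kH^\circ\cap\kH_{\le t}$ by integration over $\pi$, and then for all $f\in\kH_{\le t}$ by continuity.
\end{proof}

\section{The Paley--Wiener theorem: Part I}

\begin{definition}\label{D:spaces}
For $T\in\fa_{P_0}$ put
$$
\kV^T=\bigl\{f\in\kH\;\big|\;\chi_Q^Tf_Q=0\text{ for all }Q\bigr\},\qquad
\kP^T=\bigl\{f\in\kH\;\big|\;\chi_Q^T\,j_Qf=0\text{ for all }Q\bigr\}.
$$
Let $p^T$ be the orthogonal projection of $\kH$ onto $\kP^T$.
\end{definition}

For $d(T)\ge c_0$, the orthogonal projection onto $\kV^T$ is $\Lambda^T$. By Lemma \ref{L:support}, a function $f$ belongs to $\kP^T$ if and only if every $\check f_P(\pi,\cdot)$ is supported in the cone
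$$
\bigl\{H\in\kL_P\;\big|\;\varpi_Q(H)\le\varpi_Q(T)\text{ for all }Q\supset P\bigr\}.
$$
By the classical Paley--Wiener theorem, this means that $\widehat f_P(\pi,\lambda)$ extends holomorphically to the tube $\re\lambda\in-C_P$, and that its $L^2$-norm on the fibre over $\re\lambda$ is at most a constant times $e^{-\langle\re\lambda,T\rangle}$. In particular, $\kP^T$ is the sum of the subspaces $\kP_t^T=\kP^T\cap\kH_t$, and $p^T$ preserves each $\kH_t$.

We first show that $\kP^T$ is almost contained in $\kV^T$.

\begin{proposition}\label{P:estimate}
There is $\varepsilon>0$ such that for $d(T)\ge c_0$ and all $f\in\kH$ we have
$$
\|(1-\Lambda^T)f\|\le C\sum_Q\|\chi_Q^T\,j_Qf\|+Ce^{-\varepsilon d(T)}\|f\| .
$$
\end{proposition}

\begin{proof}
By Lemma \ref{L:norm} it suffices to estimate $B_P^Tf$ for $P\neq G$. Choose $Q\supset P$. Then $B_P^Tf=B_P^Tj_Qf+B_P^TR_Qf$, and the first summand has norm at most $\|\chi_Q^Tj_Qf\|$. Applying both parts of Lemma \ref{L:norm} to $R_Qg=g_Q-j_Qg$, we also get
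\begin{equation}\label{E:crude}
\|B_P^{T'}R_Qg\|\le C\|g\|\qquad\text{for all }g\in\kH\text{ and all }T'\text{ with }d(T')\ge c_0 .
\end{equation}

Let $H_0\in\fa_Q\subset\fa_P$ be the image of $a_Q$. The element $a_Q$ is central in $M_Q$, and $\Lambda^{T'+H_0,P}=\Lambda^{T',P}$. Therefore $B_P^{T'}\theta=\theta B_P^{T'+H_0}$, where on the right $\theta$ is a unitary operator on $L^2([G]_P)$. Hence
\begin{equation}\label{E:shift}
\|B_P^{T'+iH_0}u\|=\|B_P^{T'}\theta^iu\|\qquad(i\ge0).
\end{equation}
The root $\alpha_Q$ is positive on $H_0$, and the other simple roots vanish on $H_0$. So we can write $T=T'+NH_0$ with $d(T')\ge c_0$ and an integer $N\ge0$ such that $N\ge(d(T)-c_0)/\alpha_Q(H_0)-1$.

Let $t$ be the largest height. We may assume that $\Sigma_Q(t)$ is not empty. On this set $|\theta|$ takes finitely many values, all less than one. So Proposition \ref{P:recursion} applies to $h=\theta$ with some $b<1$. Together with (\ref{E:shift}) and (\ref{E:crude}) it gives
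$$
\|B_P^TR_Qf\|=\|B_P^{T'}\theta^NR_Qf\|\le\sum_{i<m}\bigl\|B_P^{T'+iH_0}R_Q(S_{N,i}f)\bigr\|\le Cb^N\|f\| .
$$
This proves the proposition.
\end{proof}

The next statement is exact, and it holds for every $T$.

\begin{proposition}\label{P:top}
If $f\in\kV^T\cap\kH_{\le t}$, then $f_t\in\kP^T$.
\end{proposition}

\begin{proof}
Fix $Q$. Since $\chi_Q^Tf_Q=0$, we have
$$
u:=\chi_Q^T\,j_Qf=-\chi_Q^TR_Qf .
$$
The first expression shows that $u\in L^2([G]_Q)$. By Lemma \ref{L:support}, the component of $u$ of height $t$ is $\chi_Q^Tj_Qf_t$, and we must prove that it vanishes. If $\Sigma_Q(t)$ is empty, then $u=0$. Assume that it is not empty.

Put $r=(\|\eta(\sigma)\|^2+t^2)^{1/2}$. For $c\in\Sigma_Q(t)$, let $\eta'(c)$ be the orthogonal projection of $\eta(c)$ to the span of the roots of $M_Q$. Since $|\theta(c)|\neq1$, the vector $\eta(c)$ pairs non-trivially with a cocharacter of $Z_Q$, so it does not lie in this span. Hence $\|\eta'(c)\|<\|\eta(c)\|\le r$. As only finitely many vectors occur,
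$$
r':=\max_{c\in\Sigma_Q(t)}\|\eta'(c)\|<r .
$$

For an element $\mu$ of the coroot lattice of $M_Q$, put $\psi_\mu=\sum_{w\in W_Q}e^{w\mu}$ and $h=\psi_\mu\psi_{-\mu}$. The operator $h$ is self-adjoint. It is supported on elements of $M_Q(F_v)$ on which all characters of $M_Q$ have absolute value one, so it commutes with $\chi_Q^T$. On $\Sigma_Q(t)$ we have
$$
|h|\le b_0:=|W_Q|^2\,q_v^{2r'\|\mu\|}.
$$
Let $g$ be a bounded function with compact support on $[G]_Q$, and let $b>b_0$. By Proposition \ref{P:recursion} and the continuity of $R_Q$,
$$
\langle h^Nu,g\rangle=-\sum_{i<m}\bigl\langle R_Q(S_{N,i}f),\,h^i\chi_Q^Tg\bigr\rangle=O(b^N).
$$
By Lemma \ref{L:moments}, the vector $u$ lies in the spectral subspace of $h$ for the interval $[-b_0,b_0]$.

The operator $h$ acts on the $\pi$-component by $|\psi_\mu(c(\pi))|^2$. Thus almost every $\pi$ at which the spectral family of $u$ is non-zero satisfies
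$$
|\psi_\mu(c(\pi))|\le|W_Q|\,q_v^{r'\|\mu\|}\qquad\text{for all }\mu .
$$
For complex numbers $x_w$ we have $\limsup_k|\sum_wx_w^k|^{1/k}=\max_w|x_w|$, as one sees from the poles of $\sum_w(1-x_wz)^{-1}$. Replacing $\mu$ by $k\mu$, we therefore obtain $|\langle\eta(\pi),\mu\rangle|\le r'\|\mu\|$ for all $\mu$. The vector $\eta(\pi)$ lies in the span of the roots of $M_Q$. Hence $\|\eta(\pi)\|\le r'<r$, and $t(\pi)<t$ by Lemma \ref{L:height}.
\end{proof}

We can now prove the main result of this article. Put $\kV^T_{\le t}=\kV^T\cap\kH_{\le t}$ and $\kV^T_{<t}=\kV^T\cap\kH_{<t}$.

\begin{theorem}\label{T:main}
Let $G$ be a connected reductive group over a global field, and fix a cuspidal datum and a level. There are $c_1\ge c_0$ and $\varepsilon>0$ such that the following holds whenever $d(T)\ge c_1$.
\begin{enumerate}
\item On $\kH$ we have $\|\Lambda^T-p^T\|\le Ce^{-\varepsilon d(T)}$. For every $s\in\kP^T$ there is a unique $f\in\kV^T$ with $p^Tf=s$, and $\|f\|\le2\|s\|$.
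\item In this situation, $f\in\kH_{\le t}$ if and only if $s\in\kH_{\le t}$, and then $f_t=s_t$.
\item For every height $t$, the map $f\mapsto f_t$ gives an exact sequence
$$
0\lar\kV^T_{<t}\lar\kV^T_{\le t}\lar\kP^T_t\lar0 .
$$
\end{enumerate}
\end{theorem}

\begin{proof}
Let $0\neq f\in\kV^T$, and let $t$ be the largest height with $f_t\neq0$. By Proposition \ref{P:top} we have $p^Tf_t=f_t$. Since $p^T$ preserves the decomposition by heights, $p^Tf$ has the same largest height and the same top component as $f$. This proves (2). It also shows that $\kV^T\cap(\kP^T)^\perp=0$.

By Proposition \ref{P:estimate} we have $\|(1-\Lambda^T)p^T\|\le Ce^{-\varepsilon d(T)}$. Choose $c_1$ such that the coefficient of $\|f\|$ in that proposition is at most $1/8$ for $d(T)\ge c_1$. Then (1) follows from Lemma \ref{L:projections}. Finally, (3) follows from (1), (2) and Proposition \ref{P:top}.
\end{proof}

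\begin{corollary}\label{C:compact}
Let $F$ be a function field, and let $\kH^c\subset\kH$ be the subspace of functions with compact support. Then $\kH^c_{\le t}/\kH^c_{<t}\cong\bigcup_T\kP_t^T$ as modules over the Hecke algebra of level $K$. The space $C_c([G])^K$ is the direct sum of the spaces $\kH^c$ over finitely many cuspidal data.
\end{corollary}

\begin{proof}
A function with compact support is fixed by $\Lambda^T$ for large $d(T)$. Conversely, on a Siegel set we have $f=f_Q$ wherever $\alpha_Q(H_{P_0})$ is large \cite[I.2.7]{MW}. So every function fixed by $\Lambda^T$ has compact support. Hence $\kH^c=\bigcup_T\kV^T$, and Theorem \ref{T:main} applies. The map $f\mapsto f_t$ commutes with Hecke operators. The last claim holds because $\Lambda^T$ preserves each $L^2_\fX$, and only finitely many cuspidal data have level $K$.
\end{proof}

\begin{remark}
Over a number field, our constant $c_1$ depends on the cuspidal datum, and we do not know a bound which is uniform in it. Over any global field, Theorem \ref{T:main} identifies the quotients of the filtration. It does not give explicit formulae for the extensions between them, which are governed by the residues of Eisenstein series.
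\end{remark}

\section{The Paley--Wiener theorem: Part II}

In this section $F$ is a number field. Let $U(\mathfrak g)$ be the enveloping algebra of the Lie algebra of $G(F_\infty)$, and let $\|x\|$ be a norm function on $[G]$ as in \cite[I.2.2]{MW}. The \emph{Schwartz space} $\kS\subset\kH$ consists of the smooth functions $f\in\kH$ such that $\|x\|^r\,|Df(x)|$ is bounded for all $r>0$ and all $D\in U(\mathfrak g)$.

\begin{definition}
The \emph{Paley--Wiener space} $\kP_t^\infty$ consists of the smooth vectors $s\in\kH_t$ with the following property. For all $D\in U(\mathfrak g)$, all $P$ and all $\pi\in\Pi_P$, the function $\lambda\mapsto\widehat{Ds}_P(\pi,\lambda)$ extends holomorphically to the tube $\re\lambda\in-C_P$, and its $L^2$-norm on the fibre over $\re\lambda$ is bounded when $\re\lambda$ varies in a bounded subset of $-C_P$.
\end{definition}

Here $D$ acts on spectral families through the induced representations. So $\kP_t^\infty$ is described by the functional equations, holomorphy on a chamber, and decay in vertical directions.

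Let $\mathcal F_t$ be the Fr\'echet space of all $s\in\kH_t$ such that $e^{r\varpi_Q(H_Q)}j_Qs$ is square integrable for all $Q$ and all $r\ge0$. A right translation by an element of a compact set changes $H_Q$ by a bounded amount. So $\mathcal F_t$ is a continuous representation of $G(F_\infty)$. By Lemma \ref{L:support}, H\"older's inequality and the classical Paley--Wiener theorem, $\kP_t^\infty$ is the space of smooth vectors of $\mathcal F_t$.

\begin{lemma}\label{L:distance}
Let $d(T)\ge c_1$.
\begin{enumerate}
\item For $s\in\kH$ we have $\|(1-p^T)s\|\le C\sum_Q\|\chi_Q^T\,j_Qs\|$.
\item For $f\in\kH_{\le t}$ and every $Q$ we have $\|\chi_Q^T\,j_Qf_t\|\le C\|(1-\Lambda^T)f\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $y=(1-p^T)s$. Then $\chi_Q^Tj_Qy=\chi_Q^Tj_Qs$. By the choice of $c_1$ and Lemma \ref{L:projections}, we have $\|\Lambda^T-p^T\|\le1/4$. So Proposition \ref{P:estimate} gives
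$$
\|y\|\le\|(1-\Lambda^T)y\|+\tfrac14\|y\|\le C\sum_Q\|\chi_Q^Tj_Qs\|+\tfrac38\|y\| .
$$
This proves (1).

For (2) put $g=\Lambda^Tf$ and $\delta=\|f-g\|$. The sum $g_{>t}$ of the components of $g$ of height greater than $t$ has norm at most $\delta$. By Theorem \ref{T:main} there is $g'\in\kV^T$ with $p^Tg'=p^Tg_{>t}$ and $\|g'\|\le2\delta$. Then $p^T(g-g')\in\kH_{\le t}$. By the same theorem, $g-g'\in\kV^T_{\le t}$ and $(g-g')_t\in\kP^T$. Thus $f_t$ lies within distance $3\delta$ of $\kP^T$, and (2) follows because $j_Q$ is bounded.
\end{proof}

For $\xi\in C_c^\infty(G(F_\infty))$, we write $\xi*f$ for the action of $\xi$ on $f$ by right translations.

\begin{lemma}\label{L:smoothing}
Fix $\xi$, $D\in U(\mathfrak g)$ and $r>0$. Then for all $T$ with $d(T)\ge c_0$ and all $f\in\kV^T$,
$$
\sup_x\|x\|^r\,|D(\xi*f)(x)|\le Ce^{C\|T\|}\|f\| .
$$
\end{lemma}

\begin{proof}
Put $\phi=D(\xi*f)$. Every derivative of $\phi$ is bounded by a constant times $\|x\|^{r_0}\|f\|$, with $r_0$ depending only on $G$. Moreover, $\phi_Q$ vanishes where $\varpi_Q(H_Q)>\varpi_Q(T)+C$.

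Let $x$ lie in a Siegel set. Choose $Q$ for which $y=\alpha_Q(H_{P_0}(x))$ is maximal. Then $\|x\|\le Ce^{C|y|}$. If $y\le C'(1+\|T\|)$, the required bound follows from the moderate growth of $\phi$. For a suitable $C'$, the inequality $y>C'(1+\|T\|)$ implies $\phi_Q(x)=0$. Indeed, $\varpi_Q$ is a non-negative combination of simple roots in which $\alpha_Q$ occurs, and the simple roots are bounded below on the Siegel set. In this case \cite[I.2.10]{MW} gives, for every $N$,
$$
|\phi(x)|=|\phi(x)-\phi_Q(x)|\le C_N\,e^{-Ny}\|x\|^{r_0}\|f\| .
$$
Taking $N$ large proves the lemma.
\end{proof}

\begin{theorem}\label{T:Schwartz}
Let $G$ be a connected reductive group over a number field, and fix a cuspidal datum and a level. For every height $t$, the map $f\mapsto f_t$ gives an exact sequence
$$
0\lar\kS\cap\kH_{<t}\lar\kS\cap\kH_{\le t}\lar\kP_t^\infty\lar0 .
$$
It is compatible with $G(F_\infty)$ and with the Hecke operators of level $K$.
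\end{theorem}

\begin{proof}
Fix $T_1$ with $d(T_1)\ge\max(c_1,1)$ and put $T_k=kT_1$. We call a sequence \emph{rapidly decreasing} if it is $O(e^{-rk})$ for every $r$. A vector $s\in\kH_t$ belongs to $\mathcal F_t$ if and only if the sequences $\|\chi_Q^{T_k}j_Qs\|$ are rapidly decreasing.

Let $f\in\kS\cap\kH_{\le t}$. By reduction theory there is $\kappa>0$ such that, for large $k$, every square integrable function supported in $\{\|x\|\le e^{\kappa k}\}$ is fixed by $\Lambda^{T_k}$. So $\|(1-\Lambda^{T_k})f\|$ is at most the norm of $f$ outside this set, which is rapidly decreasing. By Lemma \ref{L:distance}(2) we have $f_t\in\mathcal F_t$. The same holds for all $Df$, so $f_t\in\kP_t^\infty$.

It remains to prove surjectivity. By the theorem of Dixmier and Malliavin \cite{DM}, every smooth vector of $\mathcal F_t$ is a finite sum of vectors $\xi*s$ with $\xi\in C_c^\infty(G(F_\infty))$ and $s\in\mathcal F_t$. So it suffices to lift such a vector. Put
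$$
s^{(1)}=p^{T_1}s,\qquad s^{(k)}=(p^{T_k}-p^{T_{k-1}})s\in\kP_t^{T_k}\quad(k\ge2).
$$
By Lemma \ref{L:distance}(1), we have $s=\sum_ks^{(k)}$, and the norms $\|s^{(k)}\|$ are rapidly decreasing. Theorem \ref{T:main} provides $f^{(k)}\in\kV^{T_k}_{\le t}$ with $f^{(k)}_t=s^{(k)}$ and $\|f^{(k)}\|\le2\|s^{(k)}\|$. By Lemma \ref{L:smoothing}, the series $\sum_k\xi*f^{(k)}$ converges in $\kS$. Its sum lies in $\kH_{\le t}$, and its component of height $t$ is $\xi*s$.
\end{proof}

\begin{remark}
For $G=\SL_2$ over $\mathbb Q$ and the datum of the trivial character there are two heights. The larger one belongs to the constant function. The theorem then describes the transforms of the Schwartz functions orthogonal to the constants, as in \cite{Ca1}. For $\GL_n$ over $\mathbb Q$, full level and the trivial character, the rotation invariant part of $\kS$ contains the rank $n$ part of the spherical Hall algebra of $\mathrm{Spec}\,\ZZ$ from \cite{KSV2}, taken modulo the split centre.
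\end{remark}

\section{The Hall algebra of a weighted projective curve}

Let $X$ be a smooth projective geometrically connected curve of genus $g$ over $\mathbb F_q$, with function field $F$. Let $\XX$ be obtained from $X$ by attaching weights $p_x$ to the points of a finite set $S$. A vector bundle on $\XX$ is a vector bundle $\kE$ on $X$ with a flag of length $p_x$ in each fibre $\kE_x$, $x\in S$. Its class is $\alpha=(n,d,\bm)$, where $n$ and $d$ are the rank and the degree of $\kE$, and $\bm_x$ lists the dimensions of the successive quotients of the flag at $x$.

As a vector space, the Hall algebra of $\XX$ is the tensor product of its vector bundle part, its torsion part and the group algebra of $K_0(\XX)$. The torsion part is a tensor product of Hall algebras of cyclic quivers, whose structure is known, see \cite{BS}. We describe the span $H_\alpha$ of the vector bundles of class $\alpha$.

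\subsection{Polygons and truncation}
Take $G=\GL_n$, let $K$ be the product of parahoric subgroups determined by $\bm$, and let $A$ be generated by a scalar id\`ele of degree one. By Weil's dictionary, $H_\alpha$ is the space of functions in $C_c([G])^K$ which are supported in degree $d$ modulo $n$. Parabolic subgroups correspond to flags of subbundles. We apply the preceding results to all cuspidal data of level $K$ at once. All our operators respect the grading by degree.

A \emph{polygon} is a function $T:\{0,\dots,n\}\to\ZZ$ with $T(0)=0$ and $T(n)=d$. It defines a point of $\fa_{P_0}$ whose simple roots take the values $2T(r)-T(r-1)-T(r+1)$. Let $H_\alpha^T\subset H_\alpha$ be spanned by the bundles such that $\kE$ has no subbundle of any rank $r$ and of degree greater than $T(r)$.

\begin{lemma}\label{L:polygon}
If $d(T)>\max(0,\,2g-2+\deg S)$, then $H_\alpha^T$ is the space of all $f\in L^2([G])^K$ of degree $d$ such that $\chi_Q^Tf_Q=0$ for all $Q$.
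\end{lemma}

\begin{proof}
The constant terms of an element of $H_\alpha^T$ clearly vanish beyond $T$. Conversely, let $f$ have this property, and suppose that the Harder--Narasimhan polygon of $\kE$ exceeds $T$ somewhere. Choose $r$ where the excess is largest. There the slope of the Harder--Narasimhan polygon drops by at least $d(T)$. So there is a step $\kE'$ of the filtration of rank $r$ and of degree greater than $T(r)$, and $\Ext^1(\kE/\kE',\kE'(-S))=0$ by Serre duality. It follows that $f$ and $f_Q$ agree at the points given by $\kE'\subset\kE$. Hence $f$ vanishes on $\kE$, for every choice of flags.
\end{proof}

\subsection{Vector bundles on permutohedral varieties}
For a representation $\pi$ of $\GL_r(\AA)$ put $\pi[z]=\pi\otimes z^{-\deg}$. Choose one representative in each class of discrete automorphic representations modulo such twists, on which our id\`ele acts trivially. By \cite{MW2}, these classes correspond to pairs consisting of a cuspidal class and a positive integer.

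Let $\upi=(\pi_1,\dots,\pi_l)$ be a tuple of representatives, of ranks $r_1+\dots+r_l=n$. For an ordering $o=(i_1,\dots,i_l)$ of $\{1,\dots,l\}$, let $I_o$ be the space of $K$-invariants of the representation induced from $\pi_{i_1}[z_{i_1}]\otimes\dots\otimes\pi_{i_l}[z_{i_l}]$. We identify these finite-dimensional spaces for all $z\in(\CC^*)^l$ in the usual way. The intertwining operators $M_{o'|o}(z):I_o\to I_{o'}$ are rational and satisfy the cocycle relation. The operator $M_{o'|o}$ is a product of factors indexed by the pairs $\{i,j\}$ which are ordered differently by $o$ and $o'$. Each factor depends only on $z_i/z_j$, and it is regular and unitary for $|z_i/z_j|=1$.

Let $Y_l$ be the permutohedral variety, that is, the smooth projective toric compactification of $(\CC^*)^l/\CC^*$ given by the fan of Weyl chambers. Each ordering $o$ defines a chart $\CC^{l-1}$ with coordinates $z_{i_{k+1}}/z_{i_k}$. The closed unit polydiscs $D_o$ of these charts cover $Y_l$. Put
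$$
z^{T_o}=\prod_{k=1}^lz_{i_k}^{\,T(r_{i_1}+\dots+r_{i_k})-T(r_{i_1}+\dots+r_{i_{k-1}})} .
$$
On $D_o\cap D_{o'}$ we have $|z_i/z_j|=1$ for all pairs ordered differently by $o$ and $o'$. The monomial $z^{T_o}/z^{T_{o'}}$ is a product of powers of these ratios. Hence $z^{-T_{o'}}M_{o'|o}(z)\,z^{T_o}$ is holomorphic and invertible near $D_o\cap D_{o'}$.

\begin{definition}
The vector bundle $\sB_{\upi}(T)$ on $Y_l$ is glued from the trivial bundles with fibres $I_o$ on small neighbourhoods of the $D_o$, by means of these transition functions. The finite group $W_{\upi}$ is generated by the permutations which fix the tuple $\upi$ and by the elements $\zeta\in(\CC^*)^l$ with $\pi_i[\zeta_i]\cong\pi_i$ for all $i$.
\end{definition}

The bundle is algebraic, since $Y_l$ is projective. The group $W_{\upi}$ acts on it: permutations relabel the spaces $I_o$, and $\zeta$ translates $z$ and multiplies automorphic forms by the corresponding character.

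\begin{theorem}\label{T:Hall}
Let $\XX$ be a weighted projective curve and $\alpha$ a class of vector bundles. If $d(T)$ is large enough, then the filtration of $H_\alpha^T$ by heights satisfies
$$
\gr H_\alpha^T\;\cong\;\bigoplus_{\upi}H^0\bigl(Y_l,\sB_{\upi}(T)\bigr)^{W_{\upi}} ,
$$
where $\upi$ runs over the unordered tuples of total rank $n$. The space $\gr H_\alpha$ is the sum of the spaces of invariant algebraic sections of these bundles over the open tori.
\end{theorem}

\begin{proof}
By Lemma \ref{L:polygon} and Theorem \ref{T:main}, the left-hand side is the degree $d$ part of the sum of the spaces $\kP^T$. The contribution of $\upi$ consists of the $W_{\upi}$-invariant families of square integrable functions $s_o:(S^1)^l\to I_o$ with three properties. They are homogeneous of degree $d$. They satisfy $s_{o'}=M_{o'|o}s_o$. The Fourier series of $s_o$ involves only monomials $z^H$ with
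$$
H_{i_1}+\dots+H_{i_k}\le T(r_{i_1}+\dots+r_{i_k})\qquad(1\le k<l).
$$
The last property says that $z^{-T_o}s_o$ is a power series in the coordinates of the chart $o$. Thus every invariant global section of $\sB_{\upi}(T)$ gives such a family.

Conversely, let $(s_o)$ be such a family. Choose a Laurent polynomial $\Delta$ in the ratios $z_i/z_j$, without zeros on $(S^1)^l$, such that all $\Delta M_{o|o'}$ are Laurent polynomials. For every $o'$, the Fourier series of $\Delta s_o=(\Delta M_{o|o'})s_{o'}$ is supported in a translate of the cone of $o'$. The intersection of these translates is finite, so $\Delta s_o$ is a Laurent polynomial. Hence $s_o$ is rational and regular on $(S^1)^l$, and its Fourier coefficients decay exponentially. Therefore $z^{-T_o}s_o$ is holomorphic near $D_o$, and the family is a global section.

Increasing $T$ amounts to allowing higher poles along all boundary divisors. So the last claim follows by taking the union over $T$.
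\end{proof}

Now let $X=\PP^1$, with rational weighted points. Let $U_{n,\bm}$ be the span of the products of $n$ line bundles with flag type $\bm$, in all degrees. These spaces make up the vector bundle part of the composition algebra of \cite{BS}. For a partition $\lambda$ of $n$ with $l$ parts, let $W_\lambda$ be the group of permutations of equal parts. Let $N(\lambda,\bm_x)$ be the number of matrices of non-negative integers with row sums $\lambda$ and column sums $\bm_x$.

\begin{corollary}\label{C:composition}
For a weighted projective line of any type we have $\gr U_{n,\bm}\cong\bigoplus_{\lambda\vdash n}U_\lambda$, where $U_\lambda$ is a projective module of rank $\prod_{x\in S}N(\lambda,\bm_x)$ over the ring $\CC[z_1^{\pm1},\dots,z_l^{\pm1}]^{W_\lambda}$.
\end{corollary}

\begin{proof}
Every function with compact support is a sum of products of cusp forms in the Hall algebra \cite{Ka, KSV1}. So in each degree $U_{n,\bm}$ is the space $\kH^c$ for the datum of the trivial character of the diagonal torus. By \cite{MW2}, the tuples belonging to this datum consist of the trivial representations of the groups $\GL_{\lambda_i}$, and $W_{\upi}=W_\lambda$. The dimension of $I_o$ is the product over $x\in S$ of the numbers of double cosets of two parabolic subgroups of $\GL_n(\mathbb F_q)$, of types $\lambda$ and $\bm_x$. These numbers are $N(\lambda,\bm_x)$.

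Summing Theorem \ref{T:Hall} over all degrees, we get the invariant sections of an equivariant vector bundle of this rank on $(\CC^*)^l$. The ring $\CC[z_1^{\pm1},\dots,z_l^{\pm1}]$ is free over its $W_\lambda$-invariants. So the invariant sections form a projective module, whose rank is that of the bundle.
\end{proof}

\begin{example}
Let $\XX$ be tubular of type $(2,2,2,2)$. Take $n=2$, $d=1$ and full flags, and put $k=T(1)$. Consider the functions in $H_\alpha^T$ whose sum over the flags at each weighted point is zero. They correspond to the Steinberg representation at all four points. Restricted to a Borel subgroup, this is the permutation representation on $\mathbb F_q$. So a bundle $\kO(a)\oplus\kO(1-a)$ contributes the number of orbits of its automorphism group on $\mathbb F_q^4$. This number is $q+2$ for $a=1$ and $1$ for $2\le a\le k$. The total dimension is $q+k+1$.

On the other side, the trivial representation of $\GL_2$ contributes nothing. For the pair of trivial characters, the intertwining operator is the scalar $M(u)=-\bigl(\frac{qu-1}{q-u}\bigr)^3$. The invariant sections are the functions $z_1\,y(u)(q-u)^{-3}$, where $u=z_2/z_1$ and $y$ is a Laurent polynomial with exponents between $1-k$ and $k+3$ such that $y(u)=-u^4y(1/u)$. They form a space of dimension $k+1$. The cusp forms therefore have dimension $q$, in agreement with \cite{DF}.
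\end{example}

\begin{remark}
Adding the function $r\mapsto r(n-r)$ to $T$ twists $\sB_{\upi}(T)$ by an ample line bundle. After enough such twists the higher cohomology vanishes, and the dimensions in Theorem \ref{T:Hall} are given by the equivariant Riemann--Roch formula. For curves without weights, such contributions of the continuous spectrum were evaluated by Yu \cite{Yu} by means of the trace formula.
\end{remark}

\medskip
\noindent
\textbf{Summary}. Let $G$ be a connected reductive group over a global field, and fix a level and a cuspidal datum.

\medskip
\noindent
1.~For regular $T$, Arthur's truncation operator is exponentially close in norm to the projection onto the Hardy space $\kP^T$, and its image is isomorphic to $\kP^T$ as a filtered space.

\medskip
\noindent
2.~The compactly supported functions over a function field, and the Schwartz functions over a number field, carry a finite filtration by heights. Its quotients are given by the functional equations, holomorphy on a chamber and a growth condition.

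\medskip
\noindent
3.~For the Hall algebra of a weighted projective curve, these quotients are spaces of invariant sections of the bundles $\sB_{\upi}$, one for each unordered tuple of discrete automorphic representations.

\section{Appendix: Three lemmas on operators}

\begin{lemma}\label{L:division}
Let $B$ be a monic polynomial of degree $m$ whose roots have absolute value at most $b_0$, and let $b>b_0$. The coefficients of the remainder of $Y^N$ modulo $B$ are bounded by $Cb^N$, where $C$ depends only on $m$, $b_0$ and $b$.
\end{lemma}

\begin{proof}
The remainder is
$$
\frac1{2\pi i}\oint_{|\zeta|=b}\frac{\zeta^N}{B(\zeta)}\cdot\frac{B(\zeta)-B(Y)}{\zeta-Y}\,d\zeta .
$$
On this circle $|B(\zeta)|\ge(b-b_0)^m$, and the coefficients of $B$ are bounded in terms of $m$ and $b_0$.
\end{proof}

\begin{lemma}\label{L:moments}
Let $h$ be a bounded self-adjoint operator on a Hilbert space, and let $u$ be a vector. Suppose that $\langle h^Nu,g\rangle=O(b^N)$ for all $b>b_0$ and all $g$ in a dense subspace. Then $u$ lies in the spectral subspace of $h$ for $[-b_0,b_0]$.
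\end{lemma}

\begin{proof}
Let $\rho$ be the spectral measure of the pair $(u,g)$. Near infinity, its Stieltjes transform $\int(\zeta-x)^{-1}d\rho(x)$ equals $\sum_N\langle h^Nu,g\rangle\zeta^{-N-1}$. So it extends holomorphically to $|\zeta|>b_0$. By the inversion formula of Stieltjes, $\rho$ is supported in $[-b_0,b_0]$. Thus the projection of $u$ to the complementary spectral subspace is orthogonal to every $g$.
\end{proof}

\begin{lemma}\label{L:projections}
Let $e$ and $p$ be orthogonal projections with images $V$ and $V'$. Suppose that $\|(1-e)p\|\le\delta<1$ and $V\cap V'^\perp=0$. Then $p:V\to V'$ is an isomorphism, its inverse has norm at most $(1-\delta^2)^{-1/2}$, and $\|e-p\|\le2\delta$.
\end{lemma}

\begin{proof}
The map $e:V'\to V$ is bounded below by $(1-\delta^2)^{1/2}$. The orthogonal complement of its image in $V$ is $V\cap V'^\perp=0$, so it is an isomorphism. Its adjoint $p:V\to V'$ is then an isomorphism with the same lower bound. This means that $\|(1-p)e\|\le\delta$. Finally, $e-p=e(1-p)-(1-e)p$.
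\end{proof}

\end{document}
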